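\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\V}{\mathbb V}
\newcommand{\T}{\mathbb T}
\newcommand{\co}{\mathcal O}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\rt}{\mathrm t}
\newcommand{\rs}{\mathrm s}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Igs}{Igs}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Diff}{Diff}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
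\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

\begin{document}
\title[The arithmetic inner product formula]{The arithmetic inner product formula for orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact orthogonal Shimura variety of dimension $2r-1$, we prove a form of Kudla's arithmetic inner product formula, which relates heights of special cycles to the central derivative of the $L$-function of a cusp form on $\Mp_{2r}$. The rank is arbitrary, as is the totally real field $F\neq\Q$. The cusp form may ramify at any primes and to any depth, subject to a condition on supercuspidal supports. The main step is a vanishing theorem for local heights at bad primes, which uses Igusa stacks in place of integral models.
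\end{abstract}

\maketitle

\section{Introduction}

Special cycles on orthogonal Shimura varieties are equipped with Green currents so that their heights can be computed. The expected answer is Kudla's arithmetic inner product formula \cite{Ku04}. On a Shimura variety of dimension $2r-1$, heights of special cycles of codimension $r$ should give central derivatives of standard $L$-functions on $\Mp_{2r}$.

For $r=1$ this is a version of the Gross--Zagier formula \cite{KRY,YZZ2}. The analogue for unitary groups was proved by Li and Liu \cite{LL}, under restrictions on ramification. For orthogonal groups and $r\ge2$ several ingredients are available. Garcia and Sankaran \cite{GS} constructed the Green currents and computed their archimedean intersections, and Howard \cite{How} proved the pullback formula for the resulting arithmetic cycles. Intersections at odd primes of good reduction were computed by Li and Zhang \cite{LZ} over $\Q$, and by X.~Li \cite{Li} over other totally real fields. The last paper names two obstacles to an inner product formula. One is the prime $2$. The other is that orthogonal groups have no analogue of the split places at which Li and Liu put their ramification.

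We deal with both at once. At each bad place we choose Schwartz functions whose integrals along isotropic lines vanish, and we show that the local height is then zero.

\subsection{Statement of the main result}

Let $F\neq\Q$ be a totally real field with adele ring $\A$ and standard additive character $\psi$. Fix $r\ge2$ and an incoherent, totally positive definite quadratic space $\V$ of rank $2r+1$ over $\A$. Put $G=\SO(\V)$. A sufficiently small compact open subgroup $K\subset G(\A_f)$ gives a smooth projective Shimura variety $M$ over $F$ of dimension $2r-1$. It carries special cycles $Z(T,\varphi)$ of codimension $r$, indexed by totally positive $T\in\Sym_r(F)$ and $\varphi\in S(\V_f^r)^K$. Let $C_K>0$ be half the degree of $M$ with respect to its tautological line bundle.

Let $\pi$ be a genuine cuspidal automorphic representation of $\Mp_{2r}(\A)$.

\begin{hypothesis}\label{hyp}
We assume the following throughout.
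\begin{enumerate}
\item At each real place, $\pi$ is the holomorphic discrete series of scalar weight $r+\frac12$.
\item At each finite place $v$, the representation $\pi_v$ is tempered and has a nonzero theta lift $\sigma_v$ to $\SO(\V_v)$.
\item The supercuspidal support of $\sigma_v$ lies in a Levi subgroup of $\GL_{r-1}\times\SO(V_0)$ with $\dim V_0=3$, and none of its $\GL_1$-components is $|\cdot|^{\pm1/2}$.
\end{enumerate}
\end{hypothesis}

Condition (3) holds for tempered unramified representations. It holds for the constituents of every unitary principal series of the split group, and for the Steinberg representation of the nonsplit group. It also holds for the nontrivial quadratic twists of the Steinberg representation of either group.

Write $L(s,\pi)$ for the standard $L$-function relative to $\psi$ and the discriminant of $\V$. By epsilon dichotomy \cite{GaS}, the incoherence of $\V$ says that its root number is $-1$. Its local factors are finite at $s=\frac12$, so all of its partial Euler products vanish there.

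Fix a finite set of rational primes containing $2$, $3$, and those above which $F$, $\V$ or $\pi$ ramifies. Let $\Sigma$ be the set of places above them. Outside $\Sigma$ we take $K_v$ to be the stabilizer of a self-dual lattice $L_v$. The spherical Hecke algebra $\T$ outside $\Sigma$, with integer coefficients, acts on the spherical vectors of the $\sigma_v$ through a real character $\lambda$. If $\omega$ denotes the Weil representation, the local doubling integral at the center is
\begin{equation}\label{zeta}
\mathfrak z_v=\int_{\Sp_{2r}(F_v)}\langle\omega(g)\varphi_{1,v},\varphi_{2,v}\rangle\,\overline{\langle\pi_v(g)f_{1,v},f_{2,v}\rangle}\,dg .
\end{equation}
At real places $\varphi_{i,v}$ is the Gaussian. Outside $\Sigma$ we give $\Sp_{2r}(\co_v)$ volume one and the spherical vectors norm one.

\begin{bigtheorem}\label{A}
There are a level $K$, factorizable $\Z$-valued functions $\varphi_1,\varphi_2\in S(\V_f^r)^K$ equal to $\mathbf 1_{L_v^r}$ outside $\Sigma$, and $\rt\in\T$ with $\lambda(\rt)\neq0$, with the following properties.
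\begin{enumerate}
\item The cycles $\rt Z(T,\varphi_i)$ are homologically trivial, the Beilinson--Bloch heights in
\[
\mathcal H(\tau_1,\tau_2)=\sum_{T_1,T_2}\big\langle\rt Z(T_1,\varphi_1),\rt Z(T_2,\varphi_2)\big\rangle\,q_1^{T_1}\overline{q_2^{T_2}}
\]
are defined, and $\mathcal H$ is a holomorphic Hilbert--Siegel modular form of weight $r+\frac12$ in $\tau_1$ and in $-\bar\tau_2$.
\item For all factorizable holomorphic $f_1,f_2\in\pi$ that are spherical outside $\Sigma$, the adelic Petersson product satisfies
\[
\iint\mathcal H(g_1,g_2)\overline{f_1(g_1)}f_2(g_2)\,dg_1dg_2
=C_K\lambda(\rt)^2\,\frac{(L^\Sigma)'(\frac12,\pi)}{\prod_{j=1}^r\zeta_F^\Sigma(2j)}\prod_{v\in\Sigma\cup\infty}\mathfrak z_v .
\]
\item One can choose $f_1,f_2$ so that every $\mathfrak z_v$ is nonzero.
\end{enumerate}
\end{bigtheorem}

The theorem gives the following case of the Beilinson--Bloch conjecture.

\begin{bigcorollary}\label{B}
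If $L'(\frac12,\pi)\neq0$, then the homologically trivial special cycles span a subspace of $\mathrm{CH}^r(M)_\C$ whose localization at $\ker(\lambda:\T_\C\to\C)$ is nonzero.
\end{bigcorollary}

\begin{remark}
We do not assume that the Chow-valued series $\sum Z(T,\varphi)q^T$ is modular; compare \cite{YZZ1}. If it is, then the left side of (2) is the height pairing of the arithmetic theta lifts of $f_1$ and $f_2$, as in Kudla's formulation.
\end{remark}

\begin{remark}
Let $E$ be a semistable modular elliptic curve over $F$ with a place $v_0$ of nonsplit multiplicative reduction. Suppose that $L(s,\Sym^{2r-1}E)$ has a simple zero at $s=r$. Take $\V_v$ split at good places and nonsplit at bad places other than $v_0$, and choose $\V_{v_0}$ to make $\V$ incoherent. By \cite{NT} and the multiplicity formula of \cite{GI}, there is a $\pi$ with this $L$-function that satisfies Hypothesis \ref{hyp}. So Corollary \ref{B} applies.
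\end{remark}

This is less than the full conjecture. We exclude $F=\Q$, and condition (3) excludes, for instance, supercuspidal $\sigma_v$. That condition is used only to construct test functions in Proposition \ref{test}. The geometric argument does not need it.

\subsection{Outline of the paper}

In \S\ref{s:heights} we recall the height pairing and the known identities at real places and good primes. Our global strategy is that of \cite{YZZ2} and \cite{LL}. One chooses Schwartz functions for which the cycles are disjoint, so that there are no improper intersections, and for which the bad places contribute nothing to the derivative of the Eisenstein series. The problem is then to show that they contribute nothing to the height.

In \S\ref{s:radon} we construct such functions, with the further property that a Radon transform vanishes. This uses Kudla's filtration of the Weil representation and Casselman's asymptotics of matrix coefficients.

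The core of the paper is \S\ref{s:bad}. We describe the class of a special cycle by a map of sheaves on $\Bun_G$, using the Igusa stacks of \cite{Zh,DHKZ,Kim}. At a nonbasic point, the stalk of the class depends only on the Radon transform. The reason is that a unipotent radical acts trivially there, a phenomenon familiar from Boyer's work on Lubin--Tate spaces. On the basic locus the class is made of theta series for a definite quadratic space. As in \cite{YZZ2}, these do not see $\pi$, because $L(\frac12,\pi)=0$.

In \S\ref{s:proof} we add up the local terms. The passage from Garcia--Sankaran currents to harmonic ones uses a device of Qiu \cite{Qiu}.

\section{Heights of special cycles}\label{s:heights}

This section fixes notation and states the global results that we quote.

\subsection{Special cycles}

For each real place $u$, let $V^u$ be the quadratic space over $F$ that has signature $(2r-1,2)$ at $u$ and agrees with $\V$ elsewhere. It is anisotropic, since $F\ne\Q$, and $M\otimes_{F,u}\C$ is the Shimura variety of $\SO(V^u)$.

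Write $T(x)=\frac12((x_i,x_j))$ for the moment matrix of a tuple. Let $T\in\Sym_r(F)$ be totally positive. Choose $x\in(V^u)^r$ with $T(x)=T$, and let $H$ be its stabilizer. Then
\begin{equation}\label{cycle}
Z(T,\varphi)=\sum_{g\in H(\A_f)\backslash G(\A_f)/K}\varphi(g^{-1}x)\,Z(x,g),
\end{equation}
where $Z(x,g)$ is the pushforward of the Shimura variety of $H$, translated by $g$. If there is no such $x$, the cycle is zero. These cycles are defined over $F$ and have the same description at every $u$; see \S5 of \cite{GS}. We have $\rt Z(T,\varphi)=Z(T,\rt\varphi)$ for $\rt\in\T$.

\begin{definition}
A pair $\varphi_1,\varphi_2\in S(\V_v^r)$ is \emph{regular} if $\det T(x_1,x_2)\neq0$ whenever $\varphi_1(x_1)\varphi_2(x_2)\ne0$.
\end{definition}

If a global pair is regular at one place, then $Z(T_1,\varphi_1)$ and $Z(T_2,\varphi_2)$ are disjoint. Indeed, $2r$ independent vectors cannot all be orthogonal to a negative plane.

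\subsection{The height pairing}\label{ss:height}

We use the definition of \cite{Bei}; see also Appendix B of \cite{LL}. For each finite place $v$, let $\breve F_v$ be the completed maximal unramified extension of $F_v$, and fix a prime $\ell$ different from its residue characteristic.

Let $Z_1,Z_2$ be disjoint cycles of codimension $r$ whose classes in $H^{2r}(M_{\breve F_v},\Q_\ell(r))$ vanish. Choose $\xi\in H^{2r-1}(M_{\breve F_v}\smallsetminus|Z_2|,\Q_\ell(r))$ with residue $Z_2$. Its trace over $Z_1$ is the local symbol
\[
\langle Z_1,Z_2\rangle_v\in H^1(\breve F_v,\Q_\ell(1))=\Q_\ell .
\]
We need two properties.
\begin{enumerate}
\item The symbol is the pairing of $\xi$ with the class of $Z_1$ in $H^{2r}(M_{\breve F_v},|Z_2|;\Q_\ell(r))$. It is therefore zero if that class is zero.
\item If $M$ has a smooth proper model at $v$, then homologically trivial cycles have trivial class over $\breve F_v$. Their symbol is the intersection number of any extensions to the model.
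\end{enumerate}
At a real place, $\langle Z_1,Z_2\rangle_u=\frac12\int_{M_u(\C)}g_1\star g_2$, where $dd^cg_i+\delta_{Z_i}=0$. All finite symbols in this paper will be rational numbers. The height is
\[
\langle Z_1,Z_2\rangle=\sum_{v<\infty}\langle Z_1,Z_2\rangle_v\log q_v+\sum_{u\mid\infty}\langle Z_1,Z_2\rangle_u .
\]
It vanishes if either cycle is rationally equivalent to zero. We extend it sesquilinearly.

\subsection{The arithmetic Siegel--Weil formula}

Let $\Phi\in S(\V_f^{2r})^K$. Choose a holomorphic section $\phi_s$ of the degenerate principal series of $\Mp_{4r}(\A_f)$ with $\phi_0(g)=\omega(g)\Phi(0)$. Let $E(\tau,s)$ be its Siegel Eisenstein series of weight $r+\frac12$, and write $E'_T(\tau)$ for the derivative at $s=0$ of the $T$-th Fourier term. For nonsingular $T$, let $\Diff(T)$ be the set of places at which $\V$ does not represent $T$. This set is nonempty, and $E_T$ vanishes at $s=0$ to order at least $\#\Diff(T)$.

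Write $\mathfrak g_u(T,y,\Phi)$ for the Green current of \cite{GS} on $M_u(\C)$, where $y=\mathrm{Im}(\tau_u)$. For $v\notin\Sigma$ the variety $M$ has a smooth proper model at $v$. If $\Phi$ is the characteristic function of the self-dual lattice at all places above the residue characteristic $p$ of $v$, the model carries derived special cycles $\mathcal Z(T,\Phi)$, obtained by intersecting special Cartier divisors \cite{Li}.

\begin{theorem}[Garcia--Sankaran, Li--Zhang, X.~Li]\label{asw}
Let $T\in\Sym_{2r}(F)$ be nonsingular.
\begin{enumerate}
\item If $T$ is not totally positive, then
\[
\frac12\sum_u\int_{M_u(\C)}\mathfrak g_u(T,y,\Phi)\cdot q^T=C_KE'_T(\tau).
\]
If $T$ is totally positive, every $\mathfrak g_u(T,y,\Phi)$ is zero.
\item Let $v\notin\Sigma$, and suppose that $\Phi$ and $\phi_s$ are the unramified ones above $p$. If $\Diff(T)=\{v\}$, then
\[
\deg_v\mathcal Z(T,\Phi)\cdot\log q_v\cdot q^T=C_KE'_T(\tau).
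\]
Otherwise $\mathcal Z(T,\Phi)$ has empty fiber at $v$.
\end{enumerate}
\end{theorem}

Part (1) is the nonsingular case of the main theorem of \cite{GS}. Part (2) is the semi-global formula of \cite{Li}, which extends \cite{LZ}. The constants agree for the following reason. For the measures of the local Siegel--Weil formula, the normalizing factor of the local density in \cite{LZ} takes the value $\mathrm{vol}(K_v)$ at the center. So the constant in \cite{Li} is $2/\mathrm{vol}(K\cdot\SO(\V_\infty))$ for Tamagawa measure. The Tamagawa number of $\SO(V^u)$ and the degree of the compact dual quadric are both $2$, so this constant equals $C_K$ by Hirzebruch proportionality.

\subsection{Coherent theta lifts}

\begin{lemma}\label{rallis}
Let $V'$ be an anisotropic quadratic space over $F$ with the same dimension and discriminant as $\V$. If $\pi'$ is cuspidal and nearly equivalent to $\pi$, then its global theta lift to $\SO(V')$ is zero.
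\end{lemma}

\begin{proof}
Since $\pi$ is tempered, its Arthur parameter is generic. By \cite{GI}, which rests on Arthur's classification, each $\pi'_v$ lies in the $L$-packet of $\pi_v$, and so is tempered. Its local doubling integrals therefore converge at the center. The Rallis inner product formula \cite{Yam} expresses the norm of a theta lift as a product of finitely many of them with a partial $L$-value $L^S(\frac12,\pi)$. That value is zero.
\end{proof}

\section{Schwartz functions with vanishing Radon transform}\label{s:radon}

This section is local. Fix a finite place $v$, and write $k=F_v$, $V=\V_v$, $\pi=\pi_v$ and $\sigma=\sigma_v$. Induction and Jacquet modules are normalized.

\subsection{The Radon transform}

For a nonzero isotropic $e\in V$ and $x\in(e^\perp)^r$, set
\[
R\varphi(e,x)=\int_{k^r}\varphi(x_1+c_1e,\ldots,x_r+c_re)\,dc .
\]
We call $\varphi\in S(V^r)$ \emph{cuspidal} if $R\varphi=0$.

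Let $P_e$ be the stabilizer of the line $ke$. Scaling $e$ by $t$ scales the measure by $|t|^r$, while $\delta_{P_e}^{1/2}=|t|^{r-1/2}$. So $R$ is an $\SO(V)$-equivariant map
\begin{equation}\label{R}
R:S(V^r)\to\Ind_{P_e}^{\SO(V)}\big(|\cdot|^{1/2}\otimes S((e^\perp/e)^r)\big).
\end{equation}

\begin{proposition}\label{test}
There are a regular pair of cuspidal $\Z$-valued functions $\varphi_1,\varphi_2\in S(V^r)$ and vectors $f_1,f_2\in\pi$ for which \eqref{zeta} is nonzero.
\end{proposition}

Since $\pi$ is tempered, its full theta lift is the irreducible tempered representation $\sigma$. The integral \eqref{zeta} converges and is not identically zero. These facts are in \cite{GaS}, with \cite{GT} supplying Howe duality at $p=2$. Let $\theta:\omega\otimes\bar\pi\to\sigma$ be the quotient map. Then \eqref{zeta} is a nonzero constant times
\begin{equation}\label{factor}
\langle\theta(\varphi_1,f_1),\theta(\varphi_2,f_2)\rangle_\sigma .
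\end{equation}

\subsection{Jacquet modules}

Write $V=X\oplus V_0\oplus X^*$, where $X$ and $X^*$ are dual isotropic subspaces of dimension $r-1$. Let $P=LN$ be the stabilizer of $X^*$, with $L=\GL(X)\times\SO(V_0)$.

Call a smooth representation \emph{exceptional} if each of its irreducible subquotients has $|\cdot|^{\pm1/2}$ in its supercuspidal support. By Hypothesis \ref{hyp}, the Jacquet module $\sigma_N$ is nonzero and has no nonzero exceptional subquotient, either for $L$ or for $\GL(X)$. Write $\theta_N(\varphi,f)$ for the image of $\theta(\varphi,f)$ in $\sigma_N$.

Let $\mathbb P$ be the set of nonisotropic lines in $V_0$ whose orthogonal complement is anisotropic. Put $Y=k^r$, so that $V^r=\Hom(Y,V)$. Let $\Omega\subset V^r$ be the open set of $x$ such that
\begin{itemize}
\item the projection $a:Y\to X$ of $x$ is surjective, and
\item the projection $\nu(x)$ of $x(\ker a)$ to $V_0$ is a line in $\mathbb P$.
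\end{itemize}
The set $\Omega$ is stable under $P$. The map $\nu:\Omega\to\mathbb P$ is invariant under $\GL(X)N$ and equivariant for $\SO(V_0)$.

\begin{lemma}\label{span}
The vectors $\theta_N(\varphi,f)$ with $\varphi\in S(\Omega)$ and $f\in\pi$ span $\sigma_N$.
\end{lemma}

\begin{proof}
Their span is $L$-stable. If it is proper, there are an irreducible quotient $\tau$ of $\sigma_N$ and a surjection $\omega_N\to\pi\otimes\tau$ that kills $S(\Omega)$. This surjection then kills the $\Mp_{2r}$-submodule $J'\subset\omega_N$ generated by $S(\Omega)$.

We recall Kudla's filtration \cite{Ku86}. Let $W=Y\oplus Y^*$ be the symplectic space. Fourier transform in the $X^*$-component identifies $\omega$ with $S(\Hom(W,X))\otimes S(\Hom(Y,V_0))$. Filter $\omega_N$ by the rank of $w\in\Hom(W,X)$. The piece of corank $j>0$ is induced from a representation having $|\det|^{\pm j/2}$ as its $\GL_j$-factor, and so is exceptional. Our surjection is therefore nonzero on the bottom piece $J$.

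The module $J$ consists of compactly supported sections over the orbit of surjective $w$ with coisotropic kernel. The fiber at $w$ is the Weil representation $\omega_0$ of $\Mp(W_0)\times\SO(V_0)$, where $W_0=\ker w/(\ker w)^\perp$. If $a=w|_Y$ is surjective, then $\ker a$ is a line in $W_0$, and $\omega_0=S(\Hom(\ker a,V_0))$.

The conditions defining $\Omega$ do not involve the $X^*$-component. So the image of $S(\Omega)$ consists of the sections supported where $a$ is surjective, with values in the functions supported on vectors spanning a line in $\mathbb P$. Let $\omega_0'\subset\omega_0$ be the $\Mp(W_0)$-submodule generated by these functions. By a partition of unity, $J'$ is the space of all sections with values in $\omega_0'$. Hence
\[
J/J'\cong\Ind\big(C_c^\infty(\GL_{r-1})\otimes\omega_0/\omega_0'\big).
\]

Write $\tau=\rho\otimes\sigma_0$. By second adjointness, $\omega_0/\omega_0'$ has an irreducible quotient $\pi_0\otimes\sigma_0$. The $\psi_t$-Whittaker quotient of $\omega_0$ is the Schwartz space of the vectors of norm $t$. Thus $\pi_0$ can have a $\psi_t$-Whittaker functional only if $\langle t\rangle$ has a split complement in $V_0$. This allows at most one square class $t$, and none if $V_0$ is anisotropic.

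Every irreducible genuine representation of $\Mp_2$ has some Whittaker functional. Those having one for only a single square class are the even and odd elementary Weil representations. For this class $t$ they correspond to the trivial and Steinberg representations of $\SO(V_0)=\mathrm{PGL}_2$; see \cite{Wal}. So $\tau$ is exceptional, a contradiction.
\end{proof}

\begin{lemma}\label{cusp}
Let $U\subset\mathbb P$ be open. For every $\varphi\in S(\nu^{-1}U)$ and $f\in\pi$, there is a cuspidal $\varphi'\in S(\nu^{-1}U)$ with $\theta_N(\varphi',f)=\theta_N(\varphi,f)$.
\end{lemma}

\begin{proof}
Suppose that $e\in V_0\oplus X^*$ is isotropic and orthogonal to some $x\in\Omega$. Its $V_0$-component has norm zero and is orthogonal to $\nu(x)$, so that component is zero. Then $e\in X^*$ is orthogonal to $a(Y)=X$, and $e=0$.

Put $\mathcal A=S(\nu^{-1}U)$. By the last paragraph, $R\mathcal A$ lies in the part of \eqref{R} supported on the open $P$-orbit of lines $ke\not\subset V_0\oplus X^*$. By the geometric lemma, the Jacquet module of that part is induced to $\GL(X)$ from a representation whose $\GL_1$-factor is $|\cdot|^{\pm1/2}$. Since Jacquet functors are exact, $(R\mathcal A)_N$ is exceptional for $\GL(X)$.

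Let $\mathcal A_0\subset\mathcal A$ be the kernel of $R$. The $\GL(X)$-module $\theta_N(\mathcal A,f)/\theta_N(\mathcal A_0,f)$ is a quotient of $(R\mathcal A)_N$ and a subquotient of $\sigma_N$. It is therefore zero.
\end{proof}

\begin{lemma}\label{density}
Fix $\varphi\in S(\Omega)$ and $f\in\pi$. The $\sigma_N$-valued distribution $\mu(U)=\theta_N(\mathbf 1_{\nu^{-1}U}\varphi,f)$ on $\mathbb P$ has a locally constant density.
\end{lemma}

\begin{proof}
Choose a compact open subgroup $K_X\times K_0\subset L$ fixing $\varphi$. Let $l\in\mathbb P$, and let $K_l$ be its stabilizer in $K_0$. For every open normal subgroup $K'\subset K_0$, the vector $\mu(K'l)$ is fixed by $K_X\times K_l$.

The group $K_l$ contains an open subgroup of the compact torus $\SO(l^\perp)$. Each character of this torus occurs at most once in an irreducible representation of $\SO(V_0)$. So the space of $K_X\times K_l$-fixed vectors in $\sigma_N$ has finite dimension, and it is fixed by some open normal subgroup $K''\subset K_0$. Hence $\mu(hK'l)=h\mu(K'l)=\mu(K'l)$ for all $h\in K''$ and all $K'$. Thus $\mu$ is a constant vector times the invariant measure on the open set $K''l$.
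\end{proof}

\subsection{Proof of Proposition \ref{test}}

Exchanging $X$ and $X^*$ gives the opposite radical $\bar N$ and a map $\bar\nu:\bar\Omega\to\mathbb P$. The three lemmas hold for these as well. Casselman's pairing $\sigma_N\times\sigma_{\bar N}\to\C$ is nondegenerate \cite{Cas}. By Lemma \ref{span}, there are $\varphi_1\in S(\Omega)$, $\varphi_2\in S(\bar\Omega)$ and $f_1,f_2$ with
\begin{equation}\label{cass}
\langle\theta_N(\varphi_1,f_1),\theta_{\bar N}(\varphi_2,f_2)\rangle\neq0 .
\end{equation}

By Lemma \ref{density}, this number is the integral of a locally constant function on $\mathbb P\times\mathbb P$. Pairs of lines spanning a nondegenerate plane form a dense open subset. So we may cut down the supports, keeping \eqref{cass}, to $\nu^{-1}U_1$ and $\bar\nu^{-1}U_2$, where every pair in $U_1\times U_2$ spans a nondegenerate plane. By Lemma \ref{cusp} we may also take both functions to be cuspidal. Cuspidality is a linear condition defined over $\Q$, so we may take them to be $\Z$-valued.

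Let $\gamma\in L$ act on $X$ by the inverse of a uniformizer and trivially on $V_0$. Conjugation by $\gamma$ contracts $N$. For large $n$, Casselman's theorem gives
\[
\langle\theta(\gamma^n\varphi_1,f_1),\theta(\varphi_2,f_2)\rangle
=\delta_P(\gamma)^{n/2}\langle\gamma^n\theta_N(\varphi_1,f_1),\theta_{\bar N}(\varphi_2,f_2)\rangle .
\]
The operator $\gamma$ is invertible and locally finite on $\sigma_N$. By \eqref{cass}, the right side is therefore nonzero for infinitely many $n>0$.

It remains to see that $(\gamma^n\varphi_1,\varphi_2)$ is regular for large $n$. The span of $\gamma^nx_1$ tends to $X\oplus\nu(x_1)$, uniformly on the support of $\varphi_1$. Consider a vector $e$ orthogonal to this limit and to $x_2$. It lies in $X\oplus V_0$. Its $V_0$-component $e_0$ is orthogonal to $\nu(x_1)$ and $\bar\nu(x_2)$, and $e_0$ determines $e$ because $x_2$ projects onto $X^*$. Also $e$ and $e_0$ have the same norm. So these vectors form a nonisotropic line, and the limit together with $x_2$ spans a nondegenerate hyperplane. This is an open condition and the supports are compact. The proposition follows from \eqref{factor}. \qed

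\section{Special cycles at a bad prime}\label{s:bad}

Fix $v\in\Sigma$ of residue characteristic $p$, and write $\breve F=\breve F_v$.

\subsection{The vanishing theorem}

\begin{theorem}\label{vanish}
Let $(\varphi_v,\varphi'_v)$ be a regular pair of $K_v$-fixed $\Z$-valued functions, with $\varphi_v$ cuspidal. There is $\rt\in\T$ with $\lambda(\rt)\neq0$ and the following property. For all totally positive $T,T'$ and all $K$-fixed $\Z$-valued functions $\varphi=\varphi_v\otimes\varphi^v$ and $\varphi'=\varphi_v'\otimes\varphi'^v$, the class of $\rt Z(T,\varphi)$ in
\[
H^{2r}\big(M_{\breve F},|Z(T',\varphi')|;\Q_\ell(r)\big)
\]
is zero.
\end{theorem}

The proof occupies this section. Let $V=V^u$ for some $u$, and let $V_\Q$ be $V$ with the trace of its quadratic form. Let $\sG$ be the preimage of $\mathrm{Res}_{F/\Q}\SO(V)$ in $\mathrm{GSpin}(V_\Q)$. It is a central extension by $\mathbb G_m$, and the Kuga--Satake construction shows that its Shimura datum is of Hodge type. In this section $\A_f$ and $\A_f^p$ denote adeles of $\Q$.

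It suffices to prove the theorem on a finite \'etale cover. So we replace $M$ by the Shimura variety of $\sG$ at a level $K_pK^p$, where $K_p$ is a small pro-$p$ group and $K^p$ is neat and hyperspecial outside $\Sigma$. The operators in $\T$ lift to Hecke operators for $\sG$.

\subsection{Igusa stacks}

We work with v-stacks over $\overline{\mathbb F}_p$ and with the \'etale formalism of \cite{FS}. Coefficients are $\Lambda=\Z/\ell^n$, and we suppress Tate twists. The flag variety $\mathcal Q$ of $\sG$ is the quadric of isotropic lines in $V_v$, over $\breve F$. Put $\mathcal Y=[\mathcal Q/K_p]$, and let $\mathcal M$ be the diamond of $M_{\breve F}$. We write $\Bun_\sG$ for the open substack of $\sG$-bundles that is the image of the Beauville--Laszlo map $\beta$.

\begin{theorem}[Zhang, Daniels--van Hoften--Kim--Zhang, Kim]\label{igusa}
There is a v-stack $\Igs_\sG$, depending on $K^p$ but not on $K_p$, and a cartesian square
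\[
\xymatrix{
\mathcal M\ar[r]^{\pi_{HT}}\ar[d]&\mathcal Y\ar[d]^\beta\\
\Igs_\sG\ar[r]^{\bar\pi}&\Bun_\sG .}
\]
These squares are compatible with Hecke operators and with morphisms of Hodge type Shimura data. For the Siegel datum the same holds on the good reduction locus, and the Igusa stack classifies polarized abelian schemes modulo $p$, up to $p$-power quasi-isogeny.
\end{theorem}

See \cite{Zh,DHKZ}, and \cite{Kim} for functoriality and for arbitrary $p$.

The map $\beta$ is cohomologically smooth, by the proof of Theorem IV.1.19 of \cite{FS}. The stacks $\mathcal M$ and $\mathcal Y$ have $\ell$-dimension $2r$, since $\mathrm{Spd}\,\breve F$ contributes one, and $\Bun_\sG$ has dimension zero. So $\Igs_\sG$ is cohomologically smooth, and its dualizing complex is an invertible sheaf in degree zero. Since $M$ is projective, $\bar\pi$ is proper.

Let $\mathcal F$ be the direct image under $\bar\pi$ of this dualizing complex. It lies in degrees $\ge0$, it carries an action of the Hecke operators away from $p$, and
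\begin{equation}\label{bc}
\beta^!\mathcal F[-4r]=R\pi_{HT*}\Lambda .
\end{equation}
Since $\bar\pi$ is proper and its source is smooth, $\mathcal F$ is universally locally acyclic. Its stalks are therefore admissible, by Theorem V.7.1 of \cite{FS}.

Let $C$ be a complete algebraically closed extension of $\breve F$. A point $z\in\mathcal Q(C)$ gives an orthogonal bundle $\mathcal V_z$ on the Fargues--Fontaine curve of $F_v$. It is obtained from $V_v\otimes\co$ by allowing a simple pole along $z$ and imposing a simple zero modulo $z^\perp$. At the other places above $p$ the bundle remains trivial. The point $z$ is \emph{basic} if $\mathcal V_z$ is semistable.

\begin{lemma}\label{HN}
If $z$ is not basic, then the smallest subspace $X_z\subset V_v$ with $z\subset X_z\otimes C$ is isotropic. The positive slope part $\mathcal V^+$ of $\mathcal V_z$ is the modification of $X_z\otimes\co$ along $z$, and $\mathcal V^+\cong\co(1/\dim X_z)$.
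\end{lemma}

\begin{proof}
The subbundle $\mathcal V^+$ is nonzero and isotropic. Its intersection with $V_v\otimes\co$ has colength at most one in $\mathcal V^+$, and so has degree $\ge0$. A subsheaf of $V_v\otimes\co$ of degree $\geq0$ has the form $X'\otimes\co$. Thus $\mathcal V^+$ has degree one and is the modification of $X'\otimes\co$ along $z$. A bundle of degree one with positive slopes is stable. It has no trivial quotient, so $X'=X_z$.
\end{proof}

Fix a $K_p$-invariant norm on $V_v$. For small $\varepsilon>0$, let $\mathcal W\subset\mathcal Y$ be the quasi-compact open substack defined by the condition
\[
|(z,x')|\le\varepsilon\|z\|\quad\text{for some }x'\in\mathrm{supp}(\varphi'_v).
\]
Every $Z(T',\varphi')$ lies in $\pi_{HT}^{-1}\mathcal W$. By regularity, no isotropic line is orthogonal to both a point of $\mathrm{supp}(\varphi_v)$ and a point of $\mathrm{supp}(\varphi_v')$. By compactness we can choose $\varepsilon$ so that no point of $\mathcal W$ is orthogonal to a point of $\mathrm{supp}(\varphi_v)$.

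We will find $\rt$, independent of $n$, $T$ and $\varphi^v$, that kills the class of $Z(T,\varphi)$ in
\begin{equation}\label{goal}
H^{2r}(\mathcal M,\pi_{HT}^{-1}\mathcal W;\Lambda)=H^{2r}(\mathcal Y,\mathcal W;R\pi_{HT*}\Lambda).
\end{equation}
This suffices. One restricts to $|Z(T',\varphi')|$, compares analytic and algebraic \'etale cohomology, and passes to the limit over $n$ of finite groups.

\subsection{The cycle class on the stack of bundles}

Choose $x\in V^r$ with $T(x)=T$, and let $\sH\subset\sG$ be its stabilizer. In \eqref{cycle} we may fix the prime-to-$p$ component $g$ of the double coset. We give $\sH$ the prime-to-$p$ level $\sH\cap gK^pg^{-1}$. Set
\[
\Xi=\{y\in(V\otimes\Q_p)^r:T(y)=T\},\qquad
\mathcal Y_\sH=[\{(z,y)\in\mathcal Q\times\Xi:z\perp y_v\}/K_p].
\]
By Witt's theorem, $\Xi=\sG(\Q_p)/\sH(\Q_p)$. So $\mathcal Y_\sH$ is a disjoint union, over the $K_p$-orbits in $\Xi$, of quotients of the flag variety of $\sH$. We have a commutative square
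\[
\xymatrix{
\mathcal Y_\sH\ar[r]^{q}\ar[d]_{\beta_\sH}&\mathcal Y\ar[d]^\beta\\
\Bun_\sH\ar[r]^\iota&\Bun_\sG .}
\]
By Theorem \ref{igusa}, $\mathcal Z=\Igs_\sH\times_{\Bun_\sH}\mathcal Y_\sH$ is the disjoint union of the Shimura varieties occurring in \eqref{cycle}. It has $\ell$-dimension $r$.

The fiber of $\iota$ over a bundle is the space of $r$-tuples of its sections with moment matrix $T$. This is closed in a Banach--Colmez space, so $\iota_!$ is defined. Let $\mathcal F_\sH$ be the analogue of $\mathcal F$. The trace map for $\Igs_\sH\to\Igs_\sG$ gives $\iota_!\mathcal F_\sH\to\mathcal F$.

The fundamental class of $\mathcal Z$ is a map $\Lambda[2r]\to\beta_\sH^!\mathcal F_\sH$. Its adjoint $\beta_{\sH!}\Lambda[2r]\to\mathcal F_\sH$ has source in degrees $\le0$ and target in degrees $\ge0$. It therefore factors through its image
\[
\mathcal K\subset\mathcal H^0(\mathcal F_\sH).
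\]
The fundamental class is invariant under $\sH(\A_f^p)$ in the limit over all levels. Hence so is every section of $\mathcal K$.

Put $\mathcal P=\iota_!\mathcal K$ and $\mathcal G=\beta^!\mathcal P[-4r]$. Thus $\mathcal G$ is $\beta^*\mathcal P$ twisted by an invertible sheaf. The exchange map $q_!\beta_\sH^!\to\beta^!\iota_!$ and \eqref{bc} give
\begin{equation}\label{gysin}
q_!\Lambda\to\mathcal G[2r]\to R\pi_{HT*}\Lambda[2r].
\end{equation}
By transitivity of traces, the composite is the Gysin map of $\mathcal Z\to\mathcal M$. All these sheaves and maps are pulled back from $[\mathcal Q/\sG(\Q_p)]$.

The stalk of $q_!\Lambda$ at $z$ is $C_c^\infty(\{y\in\Xi:y_v\perp z\},\Lambda)$. We may assume that $\varphi$ is a pure tensor. Then $\varphi_p$ is a section of $q_!\Lambda$ that vanishes on $\mathcal W$. By \eqref{gysin} it gives a class
\[
c\in H^{2r}(\mathcal Y,\mathcal W;\mathcal G),
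\]
whose image in \eqref{goal} is the class of our cycle.

\subsection{The nonbasic locus}

Let $j$ be the open immersion of the basic stratum into $\Bun_\sG$.

\begin{proposition}\label{nonbasic}
The class $c$ comes from $H^{2r}(\mathcal Y,\mathcal W;\beta^!j_!j^*\mathcal P[-4r])$.
\end{proposition}

\begin{proof}
Let $z\in\mathcal Q(C)$ be nonbasic. We first show that $\mathcal G_z$ is concentrated in degree $2r$. Split the Harder--Narasimhan filtration as
\[
\mathcal V_z=\mathcal V^+\oplus(V_1\otimes\co)\oplus(\mathcal V^+)^\vee .
\]
The space of sections is $B\times V_1$, where $B$ is the Banach--Colmez space of $\mathcal V^+$. By Lemma \ref{HN} and Proposition II.2.5 of \cite{FS}, $B$ is a perfectoid open disc.

The moment matrix does not depend on the $B$-component. So the fiber of $\iota$ is the product of $B^r$ with a locally profinite set. Since $T$ is nonsingular, a tuple $y\in V_1^r$ with $T(y)=T$ is carried to $y+b$ by a unipotent automorphism of $\mathcal V_z$ that depends algebraically on $b\in B^r$. Hence the map to $\Bun_\sH$ is constant on each copy of $B^r$, and so is the sheaf $\mathcal K$. The claim now follows from $R\Gamma_c(B^r,\Lambda)=\Lambda[-2r]$.

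Next we show that the image of $\varphi_p$ in $\mathcal H^{2r}(\mathcal G)_z$ is zero. Let $N_z$ be the unipotent radical of the stabilizer of $X_z$ in $\SO(V_v)$, lifted to $\sG(\Q_p)$. It fixes $z$. By Lemma \ref{HN}, it acts trivially on the graded pieces of $\mathcal V_z$. So it lies in the identity component of the automorphism group, and acts trivially on the stalk of any sheaf on $\Bun_\sG$ (Proposition V.2.2 of \cite{FS}). Being divisible, it also acts trivially on the stalk of an invertible sheaf.

The stalk at $z$ of the first map in \eqref{gysin} therefore factors through $N_z$-coinvariants. A tuple $y_v\in V_v^r$ is orthogonal to $z$ exactly when it lies in $(X_z^\perp)^r$. Since $T$ is nonsingular, its $N_z$-orbit is $y_v+X_z^r$. The integral of $\varphi_v$ over this orbit is zero, by cuspidality and Fubini's theorem. So the stalk of $\varphi_p$ is killed by averaging over a large compact open subgroup of $N_z$, and is zero in the coinvariants.

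Finally, let $\mathcal G'$ be the cone of $\beta^!j_!j^*\mathcal P[-4r]\to\mathcal G$. It is a single sheaf placed in degree $2r$. So the image of $c$ in $H^{2r}(\mathcal Y,\mathcal W;\mathcal G')$ is a section of that sheaf. We have shown that this section vanishes at all points of rank one. Sheaves on $\Bun_\sG$ are overconvergent, so it is zero.
\end{proof}

\subsection{The basic locus}

Fix a basic $z\in\mathcal Q(\C_p)$. Let $V'_f$ be the quadratic space over $F\otimes\A_f$ obtained from $V\otimes\A_f$ by replacing $V_v$ with $H^0(\mathcal V_z)$. Let $\sG'_f=\sG'_p\times\sG(\A_f^p)$ be the corresponding central extension of $\SO(V'_f)$.

Let $I$ be the fiber of $\bar\pi$ over the basic point, at infinite level. It is also the fiber of $\pi_{HT}$ over $z$ at infinite level. It has an action of $\sG'_f$, and it embeds equivariantly as a closed subset of the corresponding Siegel fiber. The connected center of $\sG$ acts by scalars, so that Siegel fiber is supersingular. It is the profinite set of adelic points of a definite quaternionic unitary similitude group, modulo rational points.

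Consequently $I$ is profinite, and the stalk of $\mathcal F$ is $C^\infty(I/K^p,\Lambda)$. If $m\in I$, and $\bar A$ is the reduction of its Kuga--Satake abelian variety, then the stabilizer of $m$ is
\[
\Gamma_m=\End^0(\bar A)\cap\sG'_f\subset\End^0(\bar A)\otimes\A_f .
\]
By admissibility, $I$ has finitely many $\sG'_f$-orbits, and they are open and compact. The same remarks apply to $I_\sH\subset I$.

\begin{lemma}\label{orbit}
For each $m\in I_\sH$, there is a totally positive definite quadratic space $V'$ over $F$, with $V'\otimes\A_f=V'_f$ and $x\in V'^r$, such that $\Gamma_m=\sG'(\Q)$. Here $\sG'$ is built from $V'$ as $\sG$ was from $V$.
\end{lemma}

\begin{proof}
We use the compactness argument that goes back to Tate. Clifford multiplication embeds $V'_f$ in $\End^0(\bar A)\otimes\A_f$. Put
\[
V'=\{y\in V'_f:Fy\subset\End^0(\bar A)\}.
\]
This is a $\Gamma_m$-stable $F$-vector space, and $V'\otimes\A_f\to V'_f$ is injective. The vectors in $Fx_i$ are fixed by $\sH$, so they are endomorphisms already in characteristic zero. Hence $x\in V'^r$.

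A nonzero $y\in V'$ is fixed by the Rosati involution, and its square is the scalar $\mathrm{Tr}_{F/\Q}Q(y)$. So $\mathrm{Tr}_{F/\Q}(a^2Q(y))$ is a positive rational number for every $a\in F^\times$. It follows that $Q(y)$ is a totally positive element of $F$.

Suppose that $\dim_FV'<2r+1$. Choose a place $w\nmid p$ at which $V_w$ is split. The orbit of the proper nondegenerate subspace $V'_w$ under $\SO(V_w)$ is not compact. But it is a continuous image of the compact space $\sG'_f/\Gamma_m$, a contradiction. So $V'\otimes\A_f=V'_f$. The Clifford algebra of $V'_f$ then meets $\End^0(\bar A)$ in the Clifford algebra of $V'_\Q$, which gives $\Gamma_m=\sG'(\Q)$.
\end{proof}

On an orbit of the form $\sG'(\Q)\backslash\sG'_f$, with $V'$ as in the lemma, consider the functions
\[
\vartheta_{T,\eta}(h)=\sum_{y\in V'^r,\ T(y)=T}\eta(h^{-1}y).
\]
Here $T$ is totally positive, and $\eta\in S(V_f'^r)$ is $\Z$-valued and $K^p$-fixed. Extend them by zero to $I$. Let $\mathcal D$ be their $\Z[1/p]$-span, over all such orbits and all $T$ and $\eta$. It is an admissible representation of $\sG'_p$ with a commuting action of $\T$.

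\begin{lemma}\label{image}
The image of $j^*\mathcal P\to j^*\mathcal F$ lies in the reduction of $\mathcal D$ modulo $\ell^n$.
\end{lemma}

\begin{proof}
By Lemma \ref{orbit}, each orbit in $I_\sH$ is $\sH'(\Q)\backslash\sH'(\A_f)$, where $\sH'\subset\sG'$ is the stabilizer of $x$. The basic stalk of $\mathcal K$ consists of $\sH(\A_f^p)$-invariant functions. By weak approximation at $p$, they are constant on each orbit.

The representation $j^*\mathcal P$ is compactly induced from this stalk. The basic loci of both Igusa stacks are disjoint unions of classifying stacks of discrete groups. So the map between them is \'etale, and the trace is summation over fibers, that is, over $\sH'(\Q)\backslash\sG'(\Q)$. By Witt's theorem this is the sum that defines $\vartheta_{T,\eta}$.
\end{proof}

\begin{lemma}\label{kill}
For each open pro-$p$ subgroup $J\subset\sG'_p$, there is $\rt\in\T$ with $\rt\mathcal D^J=0$ and $\lambda(\rt)\neq0$.
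\end{lemma}

\begin{proof}
The module $\mathcal D^J$ has finite rank, so it suffices to show that $\lambda$ does not occur in its complexification. Suppose that it does. Then some automorphic representation $\sigma'$ of $\SO(V')$ with Hecke character $\lambda$ is not orthogonal to some $\vartheta_{T,\eta}$. This inner product is a Fourier coefficient of the theta lift of $\sigma'$ to $\Mp_{2r}$, so that lift is nonzero.

The lifts of $\sigma'$ to smaller metaplectic groups vanish. Otherwise $q_w^{1/2}$ would be a Satake parameter of the tempered representation $\sigma_w$ for almost all $w$. By the tower property, the lift to $\Mp_{2r}$ is cuspidal. Any irreducible summand of it is nearly equivalent to $\pi$ and has nonzero lift to $\SO(V')$. This contradicts Lemma \ref{rallis}.
\end{proof}

\begin{lemma}\label{depth}
There is an open pro-$p$ subgroup $J\subset\sG'_p$, independent of $n$, such that $R\Gamma(\mathcal Y,\mathcal W;\beta^!j_!\rho)=0$ for every smooth $\Lambda[\sG'_p]$-module $\rho$ with $\rho^J=0$.
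\end{lemma}

\begin{proof}
Taking $J$-invariants is exact, so by d\'evissage we may take $\Lambda=\mathbb F_\ell$. Let $\mathcal U$ be $\mathcal Y$ or $\mathcal W$. It is the quotient of a quasi-compact separated rigid space by a pro-$p$ group. So the functor
\[
R\Gamma(\mathcal U,\beta^!(-))=R\Hom(\beta_!\Lambda_{\mathcal U},-)
\]
commutes with direct sums, and $\beta_!\Lambda_{\mathcal U}$ is compact.

Let $A$ be its Bernstein--Zelevinsky dual, which is also compact (Theorem V.5.1 of \cite{FS}). Then $R\Gamma(\mathcal U,\beta^!j_!\rho)$ is the $\sG'_p$-homology of $j^*A\otimes\rho$. By Theorem V.4.1 of \cite{FS}, $j^*A$ is compact. It therefore lies in the thick subcategory generated by the compact induction of $\Lambda$ from $J$, for all small $J$. For that generator the homology is $\rho^J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
Choose $J$ as in Lemma \ref{depth}, and then $\rt$ as in Lemma \ref{kill}. Neither choice depends on $n$, $T$ or $\varphi^v$. Let $\rho$ be the image of $\rt\mathcal D$ in $j^*\mathcal F$. Then $\rho^J=0$.

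By Lemma \ref{image}, the composite $j_!j^*\mathcal P\to\mathcal F\xrightarrow{\rt}\mathcal F$ factors through $j_!\rho$. By Proposition \ref{nonbasic}, the result of applying $\rt$ to the cycle class in \eqref{goal} comes from $H^{2r}(\mathcal Y,\mathcal W;\beta^!j_!\rho[-4r])$. This group is zero by Lemma \ref{depth}.
\end{proof}

\section{The inner product formula}\label{s:proof}

We now compare the generating series of heights with the derivative of an Eisenstein series.

\subsection{Choice of data}

For each $v\in\Sigma$, choose $\varphi_{1,v},\varphi_{2,v}$ as in Proposition \ref{test}, and choose a small $K_v$ fixing them. Apply Theorem \ref{vanish} at every $v\in\Sigma$, to both orderings of the pair. Let $\rt$ be the product of the resulting operators.

For use in Corollary \ref{B}, fix also an arbitrary $\rs\in\T$. Set
\[
\eta_1=\rs\rt\varphi_1,\qquad\eta_2=\rt\varphi_2,\qquad\Phi=\eta_1\otimes\eta_2,\qquad Z_i(T)=Z(T,\eta_i).
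\]
By Theorem \ref{vanish}, each $Z_i(T)$ has trivial class over $\breve F_v$ for $v\in\Sigma$. In particular it is homologically trivial. By \S\ref{ss:height}, the heights are defined, and
\begin{equation}\label{badzero}
\langle Z_1(T_1),Z_2(T_2)\rangle_v=0\qquad(v\in\Sigma).
\end{equation}

We next choose the section $\phi_s$. Let $w$ be the long Weyl element for the Siegel parabolic. If $v\in\Sigma$, the moment map is submersive on the support of $\Phi_v$. So $b\mapsto\phi_{0,v}(wn(b))$ is the Fourier transform of a Schwartz function, namely the pushforward of $\Phi_v$. Let $\phi_{s,v}$ be supported on the big cell, with $\phi_{s,v}(wn(b))=\phi_{0,v}(wn(b))$.

Only the big cell then contributes to $E(\tau,s)$, so every Fourier term is a product of local Whittaker integrals. The factor at $v\in\Sigma$ is independent of $s$, and is a constant times the value at $T$ of the pushforward of $\Phi_v$. Hence
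\begin{equation}\label{Ezero}
E_T(\tau,s)=0\quad\text{if $\det T=0$ or $\Diff(T)\cap\Sigma\neq\emptyset$.}
\end{equation}

Outside $\Sigma$, the unramified theta correspondence (Chapter 5 of \cite{MVW}) shows that each element of $\T$ acts on $\bigotimes\mathbf 1_{L_v^r}$ as some spherical Hecke operator of $\Mp_{2r}$ does. Take such operators for $\rs\rt$ and for $\rt$. Apply them to the spherical section through the two factors of the doubling embedding $\Mp_{2r}\times\Mp_{2r}\to\Mp_{4r}$. This defines $\phi_s$ outside $\Sigma$.

\subsection{Comparison of Fourier coefficients}

In this subsection, $T$ runs over nonsingular matrices with diagonal blocks $T_1,T_2$, and $\tau=\mathrm{diag}(\tau_1,-\bar\tau_2)$. Thus $q^T=q_1^{T_1}\overline{q_2^{T_2}}$. We put $Z_i(T_i)=0$ unless $T_i$ is totally positive.

\begin{lemma}\label{good}
For each finite $v\notin\Sigma$,
\[
\langle Z_1(T_1),Z_2(T_2)\rangle_v\log q_v\cdot q_1^{T_1}\overline{q_2^{T_2}}=C_K\sum_{\Diff(T)=\{v\}}E'_T(\tau).
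\]
\end{lemma}

\begin{proof}
Let $p$ be the residue characteristic. By the Iwasawa decomposition, $\eta_{i,p}$ is a linear combination of translates of the lattice function by elements $n(b)m(a)$ of the Siegel parabolic. The section $\phi_{s,p}$ is the corresponding combination of translates of the spherical section. By density we may take each $a$ in $\GL_r(F)$.

The element $n(b)$ multiplies both the cycle and the Fourier term by the same scalar. For $m(a)$ we have $Z(T_i,\varphi(\,\cdot\,a))=Z({}^taT_ia,\varphi)$. This writes $Z_i(T_i)$ as a linear combination of special cycles whose Schwartz functions are unramified above $p$. Extend each of them by its derived special cycle. The intersection number of two such extensions is the sum of the degrees $\deg_v\mathcal Z(\cdot,\cdot)$ over all matrices with the given diagonal blocks. By \S\ref{ss:height}, these extensions compute the local symbol.

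Now apply Theorem \ref{asw}(2). On the Eisenstein side, the substitution $T\mapsto{}^taTa$ has the same effect as on the cycles, apart from a factor $|\det a|_p^{-s}$. This factor does not change the derivative, because $E_T(\tau,0)=0$.
\end{proof}

At a real place $u$, let $\theta_{i,u}(\tau_i)$ be the Kudla--Millson theta series attached to $\eta_i$. It is automorphic of weight $r+\frac12$, with values in closed $(r,r)$-forms on $M_u(\C)$. Its Fourier coefficients are the curvature forms $\xi_i$ of the currents $\mathfrak g_i=\mathfrak g_u(T_i,y_i,\eta_i)$. Only nonsingular $T_i$ occur, because $\eta_i$ is supported on independent tuples and $V^u$ is anisotropic.

By Hodge theory, there is a continuous linear operator $\mathcal R$ on forms with $dd^c\mathcal R\xi=\xi$ for every exact $(r,r)$-form $\xi$. Following Qiu \cite{Qiu}, put
\[
J_u(\tau_1,\tau_2)=\frac12\int_{M_u(\C)}\theta_{1,u}(\tau_1)\wedge\overline{\mathcal R\theta_{2,u}(\tau_2)} .
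\]
This is a smooth automorphic function of moderate growth.

\begin{proposition}\label{kernel}
We have
\[
\sum_{T_1,T_2}\langle Z_1(T_1),Z_2(T_2)\rangle\,q_1^{T_1}\overline{q_2^{T_2}}=C_KE'(\tau)-\sum_uJ_u(\tau_1,\tau_2).
\]
\end{proposition}

\begin{proof}
The forms $\xi_i$ are exact, so $\mathfrak g_i-\mathcal R\xi_i$ is a Green current with zero curvature. Therefore
\[
\langle Z_1(T_1),Z_2(T_2)\rangle_u=\frac12\int\mathfrak g_1\star\mathfrak g_2-\frac12\int\xi_1\wedge\mathcal R\xi_2 .
\]
By the star product formula of \cite{GS}, we have $\int\mathfrak g_1\star\mathfrak g_2=\sum_T\int\mathfrak g_u(T,y,\Phi)$. The second integral gives the Fourier coefficient of $J_u$.

By Theorem \ref{asw}(1), the real places thus account for the $J_u$ and for all nonsingular $T$ that are not totally positive. By Lemma \ref{good}, the finite places outside $\Sigma$ account for those $T$ with $\Diff(T)=\{v\}$ and $v\notin\Sigma$ finite. All other $E'_T$ vanish, either by \eqref{Ezero} or because $\#\Diff(T)>1$. All other local heights vanish by \eqref{badzero}. So the left side is the Fourier series of the smooth function on the right.
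\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{A}]
Take $\rs=1$. The right side of Proposition \ref{kernel} is automorphic in each variable, and the left side is holomorphic in $\tau_1$ and $-\bar\tau_2$. This proves (1). By strong approximation, the adelic form attached to $\mathcal H$ is the adelic version of the right side.

The integral of $\theta_{1,u}$ against $\bar f_1$ is a theta lift of $\pi$ to $\SO(V^u)$. It is zero by Lemma \ref{rallis}, so $J_u$ contributes nothing to the Petersson product. The doubling method \cite{Yam} evaluates the Petersson product of $E(\tau,s)$ as
\[
\lambda(\rt)^2\frac{L^\Sigma(s+\frac12,\pi)}{\prod_{j=1}^r\zeta_F^\Sigma(2s+2j)}\prod_{v\in\Sigma\cup\infty}\mathfrak z_v(s),
\]
where $\mathfrak z_v(s)$ is the local doubling integral of the chosen section. Since $\pi_v$ is tempered, $\mathfrak z_v(s)$ is holomorphic at $s=0$, with value $\mathfrak z_v$. Differentiating, and using $L^\Sigma(\frac12,\pi)=0$, gives (2).

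At $v\in\Sigma$, claim (3) is Proposition \ref{test}. At a real place, the Gaussian generates a copy of $\pi_v$. The integrand of \eqref{zeta} is then a nonzero constant times the squared absolute value of a matrix coefficient, so $\mathfrak z_v\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Choose $f_1,f_2$ as in Theorem \ref{A}(3). The level of the right side of Proposition \ref{kernel} does not depend on $\rs$. Holomorphic modular forms of that level and of weight $r+\frac12$ form a finite-dimensional space. On it, the Petersson product with $f_i$ is a finite linear combination $\sum_Tc_i(T)a_T$ of Fourier coefficients. Put
\[
\Theta_i=\sum_Tc_i(T)\,\rt Z(T,\varphi_i).
\]
The preceding proof, applied with arbitrary $\rs$, gives
\[
\langle\rs\Theta_1,\Theta_2\rangle=\lambda(\rs)\,C_K\lambda(\rt)^2\,\frac{(L^\Sigma)'(\frac12,\pi)}{\prod_{j=1}^r\zeta_F^\Sigma(2j)}\prod_{v\in\Sigma\cup\infty}\mathfrak z_v .
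\]
By linearity this holds for all $\rs\in\T_\C$. If $L'(\frac12,\pi)\neq0$, then $\rs\Theta_1$ is nonzero in $\mathrm{CH}^r(M)_\C$ whenever $\lambda(\rs)\neq0$. So $\Theta_1$ is nonzero in the localization.
\end{proof}

\end{document}
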